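\documentclass[a4paper,11pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theoreme}{Theorem}[section]
\newtheorem{lemma}[theoreme]{Lemma}
\newtheorem{prop}[theoreme]{Proposition}
\newtheorem{cor}[theoreme]{Corollary}
\newtheorem{definition}[theoreme]{Definition}

\def \Rks {\ {\bf Remarks.}}
\def \sm {\setminus }
\def \R {\mathbb{R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{The critical constant for quadratic curvature decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every open manifold carries a complete metric with sectional curvature at least $-(3/4+o(1))/r^2$, where $r$ is the distance to a point, and that $3/4$ is the smallest constant with this property. Below $3/4$, the curvature bound alone restricts the topology of $3$-manifolds. For instance, a simply connected one with finitely many ends has finite topological type, and a contractible one is $\R^3$. In dimension three the same constant is critical for two-sided curvature bounds.
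\end{abstract}

\section{Introduction}

Let $M$ be a complete noncompact Riemannian manifold and let $r$ be the distance to a basepoint $m_0$. How fast must the sectional curvature $K$ decay in order to restrict the topology of $M$? Abresch \cite{A} proved that a bound $K\geq -C/r^{2+\epsilon}$ forces finite topological type, which means that $M$ is homeomorphic to the interior of a compact manifold with boundary. At the scale invariant rate the situation is reversed. By Gromov \cite[p.~96]{G}, every noncompact manifold has a complete metric with $|K|\leq C/r^2$ at infinity, for a constant $C$ depending on the dimension (see also \cite[Lemma 2.1]{LS} and \cite[Section 3]{PT}). On surfaces one can even achieve $K=o(r^{-2})$, by \cite{A}.

For this reason, topological theorems on quadratic curvature decay usually come with a second geometric hypothesis. Sha and Shen \cite{SS} assume nonnegative Ricci curvature together with a volume condition, and the latter cannot be dropped \cite{JY}. Lott and Shen \cite{LS} assume slow volume growth. Lott \cite{L} assumes Euclidean volume growth and a small constant $C$. Petrunin and Tuschmann \cite{PT} assume $K=o(r^{-2})$ and a cone structure at infinity. Yeganefar \cite{Y} assumes that all asymptotic cones have a pole. In this paper we make no second geometric hypothesis, and we find the value of $C$ at which the curvature bound by itself stops restricting the topology.

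\begin{definition}
Let $M$ be a complete noncompact Riemannian manifold. At each point, let $K^-$ be the negative part of the smallest sectional curvature and let $|K|$ be the largest absolute value of a sectional curvature. We set
$$A^-(M)=\limsup_{r\to\infty}r^2K^-,\qquad A(M)=\limsup_{r\to\infty}r^2|K|.$$
\end{definition}

These numbers do not depend on the basepoint or on the scale of the metric, and $A^-\leq A$. The second is the asymptotic curvature of \cite{L,PT}, and $M$ is called asymptotically flat if $A(M)=0$. The first is finite exactly when $M$ has lower quadratic curvature decay in the sense of \cite{LS,Y}.

Recall that a $3$-manifold is irreducible if every embedded sphere bounds a ball. Our first result is the following.

\begin{theoreme}\label{rigid}
Let $M$ be a complete noncompact orientable irreducible $3$-manifold with $A^-(M)<3/4$. Then $M$ is exhausted by compact submanifolds whose boundary components are tori, and $M$ has finite simplicial volume.
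\end{theoreme}

\begin{cor}\label{finite}
Let $M$ be a complete noncompact $3$-manifold with $A^-(M)<3/4$.
\begin{itemize}
\item[1)] If $M$ is simply connected and has finitely many ends, then it has finite topological type; in fact it is $S^3$ minus finitely many points. In particular, if $M$ is contractible, then it is diffeomorphic to $\R^3$.
\item[2)] If $M$ has an end of the form $F\times[0,\infty)$, with $F$ a closed surface, then $\chi(F)\geq0$.
\end{itemize}
\end{cor}

Our second result says that at the constant $3/4$ there is no restriction at all, in any dimension.

\begin{theoreme}\label{flex}
Let $M$ be any noncompact manifold of dimension $n\geq3$.
\begin{itemize}
\item[1)] $M$ carries a complete metric with $A^-\leq3/4$.
\item[2)] If $n=3$, then $M$ carries a complete metric with $A\leq3/4$.
\item[3)] For every $n$, $M$ carries a complete metric with $A\leq1$.
\end{itemize}
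\end{theoreme}

An end over a surface with $\chi\geq0$ can be made into a flat cone or a flat cylinder. Hence these results combine to give the following.

\begin{cor}\label{sharp}
The smallest number $C$ such that every noncompact manifold has a complete metric with $A^-\leq C$ is $3/4$.

If $M$ is a noncompact $3$-manifold which is contractible or of finite topological type, then $A^-$ and $A$ attain the same minimum over all complete metrics on $M$, and this minimum is either $0$ or $3/4$. It is $3/4$ exactly when $M$ is contractible but not $\R^3$, or $M$ has an end $F\times[0,\infty)$ with $\chi(F)<0$.
\end{cor}

\noindent\Rks
\begin{itemize}
\item[i)] For example, the minimum is exactly $3/4$ on the Whitehead manifold and on $F\times\R$ when $F$ has genus at least two. The same is true on every orientable irreducible open $3$-manifold of infinite simplicial volume.
\item[ii)] Lott and Shen \cite{LS} excluded ends over surfaces of higher genus under a two-sided bound and slow volume growth. Below $3/4$, neither the upper curvature bound nor the volume hypothesis is needed.
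\item[iii)] Petrunin and Tuschmann \cite[Question 2]{PT} asked whether a manifold with small enough $A$ must carry an asymptotically flat metric. For the $3$-manifolds of Corollary \ref{sharp} the answer is yes, and the exact threshold is $3/4$.
\item[iv)] The optimality of $3/4$ is proved by means of $3$-manifolds. We do not know whether $3/4$ is optimal in each fixed dimension $n\geq4$, and we do not claim that the constant $1$ in Theorem \ref{flex} is optimal.
\end{itemize}

Here is where the constant comes from. Write the lower bound as $K\geq-b(b-1)/r^2$ with $b>1$. The principal curvatures of distance spheres are then essentially at most $b/r$, so Bishop's theorem lets their area grow like $r^{2b}$. Combining this bound with the Gauss equation and the Gauss--Bonnet formula, we show that the components which are not spheres can only grow like $r^{2b-1}$. This is slower than $r^2$ precisely when $b<3/2$, that is, when $b(b-1)<3/4$. In that case the essential part of the manifold collapses at infinity.

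When $b>3/2$ the same computation can be run backwards. A tube around a segment can be stretched alternately along and across the segment, in such a way that it returns to a flat state with a larger ratio of length to radius. Iterating this, we can make a very long curve short. Applied to a curve which is almost dense in a manifold, it brings all points so close to the basepoint that the curvature of the manifold no longer matters.

The Gauss--Bonnet formula was applied to level sets at infinity by Greene and Wu \cite{GW2} and by Eschenburg, Schroeder and Strake \cite{ESS}, in nonnegative curvature. The passage from small volume to coverings of small multiplicity is an idea of Gromov \cite{G}, used for $3$-manifolds in \cite{BBBMP}. Doubly warped metrics which shorten a curve appear, under scalar curvature bounds, in the work of Lee, Naber and Neumayer \cite{LNN} and of Kazaras and Xu \cite{KX}. There is also an analogous question about a critical constant for the decay of positive scalar curvature, for which we refer to \cite{WZ}.

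The paper is organized as follows. Section 2 collects the results that we quote. In Section 3 we prove the area estimate, and in Section 4 we deduce Theorem \ref{rigid} and Corollary \ref{finite}. In Section 5 we shorten a segment in Euclidean space, and in Section 6 we prove Theorem \ref{flex}. The last two sections are independent of the others.

\section{Preliminaries}

Unless stated otherwise, manifolds are smooth, connected and without boundary.

\subsection{The distance function}

For $x\neq m_0$, let $V_x$ be the set of velocities at $x$ of the unit speed minimal geodesics from $m_0$ to $x$. The point $x$ is regular if some vector has positive inner product with every element of $V_x$, and critical otherwise. We use two facts about this notion.

The first is the isotopy lemma \cite{C}. If $I$ is a compact interval of regular values, there is a smooth vector field $X$ near $r^{-1}(I)$ with $\langle X,v\rangle\geq1$ for all $v\in V_x$. Its flow identifies each component of $r^{-1}(I)$ with a product $F\times I$, where $F$ is a closed hypersurface isotopic to a smooth one and $r$ is the second coordinate. In particular, if $t$ is regular, then $\{r\geq t\}$ is a topological manifold with boundary $\{r=t\}$ and with finitely many components.

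The second is the Sard theorem for distance functions \cite{IT,R}: the closed set of critical values of $r$ has Lebesgue measure zero.

\begin{lemma}\label{hess}
If $b>1$ and $A^-(M)<b(b-1)$, there is $r_1>0$ such that on $\{r\geq r_1\}$
$$K\geq-\frac{b(b-1)}{r^2},\qquad \Hess r\leq\frac br\,(g-dr^2),$$
the second inequality holding in the barrier sense.
\end{lemma}
\begin{proof}
Choose $b_0\in(1,b)$ and $r_0>0$ with $K\geq-b_0(b_0-1)/r^2$ on $\{r\geq r_0\}$. Let $\gamma$ be a minimal geodesic from $m_0$ to a point $x$ with $r(x)>r_0$. The function $r_0+d(\gamma(r_0),\cdot)$ is a smooth upper barrier for $r$ at $x$. By comparison, its Hessian at $x$ is at most $(j'/j)(r(x))\,(g-dr^2)$, where
$$j(t)=t^{b_0}-r_0^{2b_0-1}t^{1-b_0}$$
solves $j''=b_0(b_0-1)t^{-2}j$ with $j(r_0)=0$. Finally, $tj'/j\to b_0$ as $t\to\infty$.
\end{proof}

Let $J(t,v)\,dt\,dv$ be the volume element in polar coordinates at $m_0$, with $J=0$ from the cut point on. For a Borel set $E\subset M$ we put
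$$a_E(t)=\int_{\{v\,:\,\exp(tv)\in E\}}J(t,v)\,dv,$$
so that $\int_E\zeta(r)\,d\!\vol=\int\zeta(t)a_E(t)\,dt$. In dimension three, Lemma \ref{hess} shows that
\begin{equation}\label{bishop}
t\mapsto t^{-2b}J(t,v)\quad\text{is nonincreasing on }[r_1,\infty).
\end{equation}

\subsection{Simplicial volume}

The simplicial volume $\|M\|\in[0,\infty]$ of an oriented open manifold is the infimum of the $\ell^1$-norms of its locally finite real fundamental cycles \cite{G}. The multiplicity of a family of sets is the largest number of them having a common point. We need the following case of Gromov's Finiteness Theorem \cite[Section 4.2]{G}, a detailed proof of which is given in \cite{FM}.

\begin{theoreme}[\cite{G,FM}]\label{gromov}
Let $M$ be a complete oriented open $n$-manifold. Suppose that the complement of a compact set is covered by a sequence of relatively compact open sets $O_j$, with multiplicity at most $n$. Suppose also that there are numbers $t_j\to\infty$ such that $O_j\subset\{r>t_j\}$, and such that the fundamental group of each component of $O_j$ has amenable image in that of $\{r>t_j\}$. Then $\|M\|<\infty$.
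\end{theoreme}

\begin{theoreme}[Bargagnati--Frigerio \cite{BF}]\label{BF}
A contractible open $3$-manifold which is not homeomorphic to $\R^3$ has infinite simplicial volume.
\end{theoreme}

Amenability will come from the generalized Margulis lemma. For sectional curvature it goes back to Fukaya and Yamaguchi \cite{FY}. We use the local form in \cite[Theorem 1]{KW}.

\begin{theoreme}[\cite{FY,KW}]\label{margulis}
There is $\epsilon_n>0$ with the following property. If a complete $n$-manifold has Ricci curvature greater than $-(n-1)$ on $B(x,1)$, then the image of $\pi_1(B(x,\epsilon_n))$ in $\pi_1(B(x,1))$ is virtually nilpotent.
\end{theoreme}

\section{An area estimate for distance spheres}

In this section $M$ is a complete noncompact $3$-manifold, and $b$ and $r_1$ are as in Lemma \ref{hess}.

\begin{lemma}\label{area}
Let $I\subset(r_1,\infty)$ be a compact interval of regular values, and let $N\cong F\times I$ be a component of $r^{-1}(I)$. Then, in the sense of distributions on the interior of $I$,
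$$\big(t^{1-2b}a_N\big)'\leq\frac{2\pi}{b}\,\chi(F)\,t^{2-2b}.$$
\end{lemma}
\begin{proof}
By Lemma \ref{hess}, $f=r^2/2$ satisfies $\Hess f\leq bg$ near $N$ in the barrier sense. The convolution smoothing of Greene and Wu \cite{GW1} gives smooth functions $f_k$ which converge uniformly to $f$ near $N$ and satisfy $\Hess f_k\leq b_kg$, with $b_k\to b$. Put $u_k=\sqrt{2f_k}$ and $p_k=|\nabla u_k|$.

The $f_k$ are uniformly semiconcave. Hence, if $x_k\to x$, the vectors $\nabla u_k(x_k)$ are bounded and all their limits lie in the convex hull of $V_x$. It follows that $p_k\to1$ almost everywhere. It also follows that, for large $k$, we have $Xu_k\geq1/2$ on $N$, and that $p_k$ is bounded above and away from zero there, uniformly in $k$. Fix a compact interval in the interior of $I$. For $t$ in this interval and $k$ large, $F_{k,t}=N\cap\{u_k=t\}$ is a smooth surface which meets each flow line of $X$ once, so it is homeomorphic to $F$. Let $a_k(t)$ be its area.

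Let $B$ be the restriction of $\Hess u_k$ to the tangent planes of $F_{k,t}$. Since $\Hess f_k=du_k^2+u_k\Hess u_k$, both eigenvalues of $B$ are at most $b_k/t$. Therefore $\det(b_k/t-B)\geq0$, that is,
$$\frac{b_k}{t}\tr B\leq\det B+\frac{b_k^2}{t^2}.$$
The second fundamental form of $F_{k,t}$ is $B/p_k$. By the Gauss equation, the Gauss curvature of $F_{k,t}$ is thus at least $p_k^{-2}\det B-b(b-1)/r^2$. The first variation of area gives $a_k'=\int_{F_{k,t}}p_k^{-2}\tr B$. By the Gauss--Bonnet formula we conclude that
$$\frac{b_k}{t}\,a_k'(t)\leq2\pi\chi(F)+\int_{F_{k,t}}\Big(\frac{b(b-1)}{r^2}+\frac{b_k^2}{t^2p_k^2}\Big).$$

For a test function $\zeta$ and a bounded function $q$, the coarea formula reads
$$\int\zeta(t)\Big(\int_{F_{k,t}}q\Big)dt=\int_N\zeta(u_k)\,q\,p_k\,d\!\vol.$$
By dominated convergence, $a_k\to a_N$ as distributions, and the inequality above passes to the limit:
$$\frac bt\,a_N'\leq2\pi\chi(F)+\frac{b(2b-1)}{t^2}\,a_N .$$
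This is the assertion.
\end{proof}

Now assume that $M$ is orientable, irreducible and not homeomorphic to $\R^3$. An increasing union of open $3$-cells is homeomorphic to $\R^3$, by \cite{B}. So, after increasing $r_1$, we may assume that $B(m_0,r_1)$ is not contained in any embedded ball.

A \emph{pocket} is a component of $\{r\geq t\}$, for some regular value $t>r_1$, which is homeomorphic to a closed ball. Let $P$ be the union of all pockets and let
$$Q=\{r>r_1\}\sm P.$$
Two pockets are either nested or disjoint. The definition also gives at once:
\begin{equation}\label{forward}
\text{a connected subset of $\{r\geq t\}$ which meets $P\cap\{r=t\}$ lies in $P$.}
\end{equation}

\begin{lemma}\label{pockets}
The set $P$ is open, and each compact connected subset of $P$ lies in a pocket. If $N\cong F\times I$ is as in Lemma \ref{area}, then either $N\subset P$, or $N\subset Q$ and $\chi(F)\leq0$.
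\end{lemma}
\begin{proof}
Let $S$ be a spherical component of a regular level $\{r=t\}$, with $t>r_1$. It bounds a ball $D$. The connected set $\{r<t\}$ misses $S$ and is not contained in $D$, so it misses $D$. Since $r<t$ on one side of $S$, the ball $D$ is a component of $\{r\geq t\}$. Thus $S$ bounds a pocket.

Lowering $t$ slightly, we see that each pocket lies in the interior of another one. So $P$ is open, and a compact subset of $P$ is covered by finitely many pockets. The maximal ones among these are disjoint, which proves the first statement.

If $F$ is a sphere, then the bottom of $N$ bounds a pocket, and this pocket contains $N$. Suppose next that $N$ meets a pocket $D$ of level $t$. If $t\leq\min I$, then $N\subset D$. Otherwise $t\in I$. Then $D$ contains the connected set $N\cap\{r\geq t\}$, so $N\cap\{r=t\}$ is the sphere $\partial D$, and again $N\subset P$.
\end{proof}

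For regular $t>r_1$, let $\chi(t)\leq0$ be the Euler characteristic of $Q\cap\{r=t\}$. The next proposition improves the exponent $2b$ in \eqref{bishop} by one.

\begin{prop}\label{growth}
There is a constant $C$ such that $a_Q(t)\leq Ct^{2b-1}$ for $t\geq2r_1$. Moreover,
$$\int_{2r_1}^\infty|\chi(t)|\,t^{2-2b}\,dt<\infty .$$
\end{prop}
\begin{proof}
By \eqref{forward}, a minimal geodesic from $m_0$ which has entered $P$ stays in $P$. Together with \eqref{bishop}, this shows that $t^{-2b}a_Q$ is nonincreasing on $(r_1,\infty)$. Hence $y=t^{1-2b}a_Q$ has locally bounded variation, and the singular part of its derivative is nonpositive. By Lemmas \ref{area} and \ref{pockets}, $y'\leq(2\pi/b)\chi(t)t^{2-2b}$ on the set of regular values, which has full measure. Therefore
$$y(T)+\frac{2\pi}b\int_{2r_1}^T|\chi(t)|\,t^{2-2b}\,dt\leq y(2r_1)$$
for all $T\geq2r_1$. Both terms on the left are nonnegative.
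\end{proof}

\section{Topology below the critical constant}

Let $M$ be as in Theorem \ref{rigid}. The space $\R^3$ is exhausted by solid tori and has zero simplicial volume, so we assume that $M$ is not $\R^3$. We choose $b\in(1,3/2)$ with $A^-(M)<b(b-1)$ and keep the notation of Section 3. We first show that a neighborhood of $Q$ collapses at infinity. Put
$$Q^+=\{y\;:\;r(y)\geq4r_1,\ d(y,Q)\leq r(y)/4\}.$$

\begin{lemma}\label{collapse}
We have $\int_{Q^+}r^{-3}\,d\!\vol<\infty$.
\end{lemma}
\begin{proof}
Let $t\geq4r_1$ and let $y\in Q^+$ with $t\leq r(y)\leq2t$. Let $z$ be the point with $r(z)=t/2$ on a minimal geodesic from $m_0$ to $y$. Then $z$ is joined to $Q$, through $y$, by a path in $\{r\geq t/2\}$. So $z\in Q$ by \eqref{forward}. By \eqref{bishop} and Proposition \ref{growth},
$$\vol\big(Q^+\cap\{t\leq r\leq2t\}\big)\leq4^{2b}\,t\,a_Q(t/2)\leq C't^{2b}.$$
Since $2b<3$, the lemma follows by summing over dyadic annuli.
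\end{proof}

Fix $\kappa=\min(1/200,\epsilon_3/20)$, with $\epsilon_3$ as in Theorem \ref{margulis}.

\begin{lemma}\label{cover}
For $T$ large, there are points $x_1,x_2,\dots$ with $T\leq r(x_i)\to\infty$ and an open cover $\{O_i\}_{i\geq0}$ of $M$ of multiplicity at most $3$, such that
$$O_i\subset B(x_i,5\kappa r(x_i))\quad\text{for }i\geq1,\qquad \overline{O_0}\cap\{r\geq T\}\subset P.$$
\end{lemma}
\begin{proof}
Let $T\geq8r_1$. Choose a maximal family of points $x_i\in Q\cap\{r\geq T\}$ such that the balls $B(x_i,\rho_i/3)$ are disjoint, where $\rho_i=\kappa r(x_i)$. The family is infinite, because a ray from $m_0$ never enters a pocket, and $r(x_i)\to\infty$. By maximality, the balls $B(x_i,\rho_i)$ cover $Q\cap\{r\geq T\}$.

The balls $B_i=B(x_i,5\rho_i)$ lie in $Q^+\cap\{r\geq T/2\}$. If $B_i$ meets $B_j$, then $\rho_i$ and $\rho_j$ are comparable. By the Bishop--Gromov inequality, each $B_i$ meets a bounded number of the others. Here and below, the bounds do not depend on $T$ or $i$.

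Put $d_0=3$ and $d_i=d(x_i,\cdot)/\rho_i$ for $i\geq1$. Let $\theta_0,\theta_1,\dots$ be independent random numbers, uniformly distributed in $[0,1]$, and put
$$f_i=\theta_i-d_i,\qquad f=\max_{i\geq0}f_i\geq-3.$$
If $i\geq1$, then $f_i\leq-4$ outside $B_i$, so $f$ is locally a maximum of finitely many functions.

Suppose that $f_i(x)=f_j(x)=f_k(x)=f_l(x)=f(x)$ for four distinct indices, with $i\geq1$. Then $x$ lies in the balls $B_\nu$ for all nonzero indices $\nu$ among the four. So for given $i$, only a bounded number of triples $(j,k,l)$ can occur. Moreover, the random vector $(\theta_j-\theta_i,\theta_k-\theta_i,\theta_l-\theta_i)$, which has density at most $1$, belongs to the image of $B_i$ under the map
$$(d_j-d_i,\ d_k-d_i,\ d_l-d_i):B_i\to\R^3.$$
This map has Lipschitz constant at most $C/\rho_i$, so its image has measure at most $C\rho_i^{-3}\vol(B_i)$. The probability that the maximum is attained four times at some point of $M$ is therefore at most
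$$C\sum_{i\geq1}\rho_i^{-3}\vol(B_i)\leq C'\int_{Q^+\cap\{r\geq T/2\}}r^{-3}\,d\!\vol.$$
By Lemma \ref{collapse} this is less than $1$ for $T$ large. We can thus fix the $\theta_i$ so that the maximum is never attained four times.

Let $G(x)$ be the larger of $f(x)-1$ and the fourth largest of the numbers $f_i(x)$. Then $G$ is continuous and $G<f$. The sets $O_i=\{f_i>G\}$ form an open cover of multiplicity at most $3$. For $i\geq1$ we have $f_i>-4$ on $O_i$, so $O_i\subset B_i$. On $\overline{O_0}$ we have $f_0\geq f_i-1$, and hence $d_i\geq1$, for all $i\geq1$. Thus $\overline{O_0}$ misses $Q\cap\{r\geq T\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
For regular $t>r_1$, let $M_t$ be the union of $\{r\leq t\}$ and the bounded components of $\{r\geq t\}$. These compact submanifolds increase with $t$ and exhaust $M$. By \eqref{forward}, $\partial M_t\subset Q\cap\{r=t\}$. Since $2-2b>-1$, Proposition \ref{growth} gives arbitrarily large regular values $t$ with $\chi(t)=0$. For these values all components of $\partial M_t$ are tori, by Lemma \ref{pockets}. This proves the first assertion.

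For the second, take the cover of Lemma \ref{cover} and let $P_\alpha$ be the components of $P$. The sets
$$O_i\quad(i\geq1)\qquad\text{and}\qquad O'_\alpha=O_0\cap\{r>T\}\cap P_\alpha$$
cover $\{r>T\}$ with multiplicity at most $3$. We discard the empty ones and check the hypotheses of Theorem \ref{gromov}.

Rescaled to radius $1$, the ball $B(x_i,r(x_i)/4)$ has $K\geq-1/12$. By Theorem \ref{margulis} and the choice of $\kappa$, the hypothesis holds for $O_i$ with $t_i=r(x_i)/2$.

Each $P_\alpha$ is simply connected, by Lemma \ref{pockets}. So the amenability hypothesis holds for $O'_\alpha$ with $t_\alpha=\inf_{P_\alpha}r-1$. It remains to see that the $O'_\alpha$ are bounded and that only finitely many $t_\alpha$ lie below any given number. Let $t>r_1$ be regular and suppose that $P_\alpha$ meets $\{r\leq t\}$. By Lemma \ref{pockets}, every point of $P_\alpha$ lies in a pocket of level at most $t$, and so $P_\alpha\subset M_t$. In particular $P_\alpha$ is bounded. The compact set $M_t\cap\overline{O_0}\cap\{r\geq T\}$ lies in the open set $P$, so it meets only finitely many components of $P$. Hence only finitely many such $\alpha$ have $O'_\alpha\neq\emptyset$. Theorem \ref{gromov} now gives $\|M\|<\infty$.
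\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
We use the following observation. Let $E\subset M$ be a closed noncompact domain with compact boundary. Glue a compact manifold to $E$, or to a finite cover of $E$, along the whole boundary, and extend the metric arbitrarily. The resulting complete manifold $M'$ has $A^-(M')\leq A^-(M)$, because the distance to $\partial E$ inside $E$ is at most $r$ plus a constant.

1) We use induction on the number of ends. If $M$ has one end, then $H_2(M)\cong H^1_c(M)=0$, so $M$ is contractible. It is then irreducible by the Poincar\'e conjecture, and Theorems \ref{rigid} and \ref{BF} show that it is $\R^3$. If $M$ has several ends, then $\pi_2(M)=H_2(M)\neq0$. The sphere theorem gives an embedded sphere which is nonzero in homology. It separates $M$ into two noncompact pieces. Capping them with balls gives two simply connected manifolds with fewer ends and with $A^-<3/4$. By induction, $M$ is a connected sum of finitely many copies of $\R^3$.

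2) Passing to a double cover of the end, we may assume that $F$ is orientable. Gluing a handlebody to $F\times[0,\infty)$ gives an orientable irreducible manifold with $A^-<3/4$. By Theorem \ref{rigid}, some union of tori in $F\times(0,\infty)$ is homologous to $F$. One of these tori maps to $F$ with nonzero degree, so $\chi(F)\geq0$.
\end{proof}

\section{Shortening a segment}

We prove the three parts of Theorem \ref{flex} together. Put $c_0=3/4$ in cases 1) and 2), and $c_0=1$ in case 3). Given a function $d\geq0$, we say that the curvature is \emph{$c$-controlled by $d$} if $d^2K\geq-c$ in case 1), and if $d^2|K|\leq c$ in cases 2) and 3).

On $\R\times\R^{n-1}$, let $s$ be the first coordinate and let $\rho$ be the distance to the axis $\R\times\{0\}$. We consider metrics
\begin{equation}\label{form}
d\rho^2+\phi(s,\rho)^2\,ds^2+f(s,\rho)^2\,g_{S^{n-2}}.
\end{equation}
We call such a metric \emph{standard} where $\phi=1$ and $f=\rho$. A reparametrization of $s$ preserves the form \eqref{form}, and radial segments always have their Euclidean length.

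\begin{lemma}\label{string}
Let $c>c_0$. There are $R>1$ and $\Lambda_0>0$ such that, for all $\Lambda\geq\Lambda_0$ and all $\Lambda'\in[\Lambda,4R\Lambda]$, there is a smooth metric \eqref{form} with the following properties.
\begin{enumerate}
\item It is standard where $\rho\leq1$ and where $s\notin[0,\Lambda]$.
\item For $\rho\geq R$ we have $f=\rho$, the function $\phi$ depends only on $s$, and $\int_0^\Lambda\phi\,ds=\Lambda'$.
\item Its curvature is $c$-controlled by $\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $t=\log\rho$, and denote $t$-derivatives by dots. We will choose $T>0$ and smooth functions $u(t)$, $v(t)$ such that
\begin{equation}\label{uv}
u=v=0\ \text{ for }t\leq0,\qquad v=0\ \text{ and }\ u=u(T)\geq T+\log8\ \text{ for }t\geq T.
\end{equation}
Fix a smooth function $\sigma_0:\R\to[0,1]$, supported in $(0,1)$ and equal to $1$ on $[1/4,3/4]$. For $\theta\in[0,1]$ put
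$$R=e^T,\qquad\sigma(s)=\theta\sigma_0(s/\Lambda),\qquad\phi=e^{\sigma u},\qquad f=\rho\,e^{\sigma v}.$$
Property 1 is clear. For $\rho\geq R$, the integral $\int_0^\Lambda\phi\,ds$ equals $\Lambda$ when $\theta=0$ and is at least $4R\Lambda$ when $\theta=1$. So property 2 holds for a suitable $\theta$.

The metric is flat outside $1\leq\rho\leq R$. It is a warped product over the $(\rho,s)$-plane. Let $e_0=\partial_\rho$ and $e_1=\partial_s/\phi$, and let $e_2,\dots,e_{n-1}$ be orthonormal and tangent to the sphere. Put
$$\beta_1=\sigma\dot u,\qquad\beta_2=1+\sigma\dot v.$$
Apart from terms containing an $s$-derivative of $f$, the curvature operator is diagonal in the basis $e_i\wedge e_j$. Multiplied by $\rho^2$, its eigenvalues are
\begin{align*}
k_{01}&=-\beta_1(\beta_1-1)-\dot\beta_1, & k_{12}&=-\beta_1\beta_2,\\
k_{02}&=-\beta_2(\beta_2-1)-\dot\beta_2, & k_{23}&=e^{-2\sigma v}-\beta_2^2,
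\end{align*}
where $k_{23}$ occurs only if $n\geq4$. Once $u$ and $v$ are fixed, the omitted terms are $O(1/\Lambda)$, uniformly in $\theta$. It therefore suffices to bound the $k_{ij}$ by a constant smaller than $c$, for all $\sigma\in[0,1]$, and then to take $\Lambda_0$ large.

Let $\eta>0$ be small. For every $I\geq2/\eta$ there is a smooth function $\xi:\R\to[0,1]$ with $|\dot\xi|\leq\eta$ and $\int\xi=I$, supported in an interval of length $I+2/\eta$. We call it a bump of mass $I$. Let $\tau$ be large and put $T=\tau+5/\eta$.

\emph{Cases 1) and 2).} Choose $b\in(3/2,2)$ with $b(b-1)<c$. Take bumps $\xi_1$ and $\xi_2$ of masses $(b-1)\tau$ and $(2-b)\tau$, with disjoint supports in $(0,T)$ and with $\xi_1$ coming first. Define $u$ and $v$ by
$$\dot u=b\,\xi_1+(b-1)\,\xi_2,\qquad\dot v=-(2-b)\,\xi_1+(b-1)\,\xi_2.$$
Then $v\leq0$, $v(T)=0$ and $u(T)=2(b-1)\tau$. Since $b>3/2$, condition \eqref{uv} holds for $\tau$ large.

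We have $0\leq\beta_i\leq b$ and $|\dot\beta_i|\leq2\eta$. So $k_{01}$ and $k_{02}$ lie between $-b(b-1)-2\eta$ and $1/4+2\eta$.

On the support of $\xi_1$ we have $\beta_1\beta_2=bx(1-(2-b)x)$, with $x=\sigma\xi_1$. This is increasing for $x\in[0,1]$, because $b>3/2$. On the support of $\xi_2$ we have $\beta_1\beta_2=(b-1)x(1+(b-1)x)$, with $x=\sigma\xi_2$. Both expressions equal $b(b-1)$ at $x=1$. Hence $-b(b-1)\leq k_{12}\leq0$ everywhere. For small $\eta$, this settles case 2).

In case 1) we also need a lower bound for $k_{23}$. Where $\xi_2\leq2\eta$, we have $\beta_2\leq1+2\eta$ and $v\leq0$, so $k_{23}\geq1-(1+2\eta)^2$. Where $\xi_2\geq2\eta$, we have
$$-v(t)=(b-1)\int_t^T\xi_2\geq(b-1)\frac{\xi_2(t)^2}{2\eta}\geq\dot v(t).$$
There $e^{-\sigma v}\geq1+\sigma\dot v=\beta_2$, so $k_{23}\geq0$.

\emph{Case 3).} Choose $b\in(1,2)$ with $b<c$. Take $v=0$ and $\dot u=b\,\xi$, where $\xi$ is a bump of mass $\tau$ supported in $(0,T)$. Then $u(T)=b\tau$, so \eqref{uv} holds for $\tau$ large. Now $k_{02}=k_{23}=0$, $-b\leq k_{12}\leq0$, and $-b(b-1)-2\eta\leq k_{01}\leq1/4+2\eta$.
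\end{proof}

By nesting these metrics we can shorten an arbitrarily long segment to a fixed length, changing the metric only in a region of sublinear width.

\begin{prop}\label{short}
Let $c>c_0$. There are $L>0$ and a nondecreasing function $w:[0,\infty)\to[1,\infty)$, with $w(s)/s\to0$ as $s\to\infty$, such that for every $S\geq L$ there is a smooth metric $g_S$ of the form \eqref{form} with the following properties.
\begin{enumerate}
\item It is standard outside $\{0\leq s\leq S,\ \rho\leq w(s)\}$.
\item For $\rho\leq1$ we have $f=\rho$, the function $\phi$ depends only on $s$, and $\int_0^S\phi\,ds=L$.
\item Its curvature is $c$-controlled by $\rho$.
\end{enumerate}
\end{prop}
\begin{proof}
With $R$ and $\Lambda_0$ as in Lemma \ref{string}, put
$$L_j=(2R)^j\Lambda_0,\qquad E_0=0,\qquad E_{j+1}=E_j+L_{j+1},\qquad S_j=E_j+L_j.$$
Let $L=L_0$, and let $w=R^{j+1}$ on $[E_j,E_{j+1})$. For $j\geq1$ we have $w(s)/s\leq R^{j+1}/L_j=2^{-j}R/\Lambda_0$ on this interval, so $w(s)/s\to0$.

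We show by induction that $g_{S_j}$ exists and can be taken standard for $\rho\geq R^j$. For $j=0$ we take the Euclidean metric. Given $g_{S_j}$, let $S\in[S_j,S_{j+1}]$. Since $S_{j+1}-E_j=2L_{j+1}=4RL_j$, we can apply Lemma \ref{string} with
$$\Lambda=L_j/R^j\geq\Lambda_0,\qquad\Lambda'=(S-E_j)/R^j.$$
Dilate the resulting metric by $R^j$ and translate it, so that it is standard outside $\{E_j\leq s\leq S_j,\ \rho\geq R^j\}$. Use it in place of $g_{S_j}$ on $\{\rho\geq R^j\}$.

Now reparametrize $s$, leaving it unchanged for $s\leq E_j$, so that $\phi=1$ for $\rho\geq R^{j+1}$. The interval $[E_j,S_j]$ becomes $[E_j,S]$. The new metric is unchanged for $s\leq E_j$, and it is standard for $s\geq S$ and for $\rho\geq R^{j+1}$. As $w\geq R^{j+1}$ on $[E_j,\infty)$, it has property 1. Properties 2 and 3 are preserved by the construction. This gives $g_S$ for all $S\in[S_j,S_{j+1}]$ and completes the induction.
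\end{proof}

\section{Metrics at the critical constant}

We first find the curves to which Proposition \ref{short} will be applied. Let $D(a)$ be the closed Euclidean ball of radius $a$ in $\R^{n-1}$.

\begin{lemma}\label{dense}
Let $X$ be a compact Riemannian $n$-manifold with boundary, $n\geq3$, whose metric is a product near $\partial X$ and is flat near two points $x_0\neq x_1$ of $\partial X$. Let $\delta>0$. After changing the metric away from $\partial X$, there is an embedded arc $Z$ from $x_0$ to $x_1$ with the following properties.
\begin{enumerate}
\item A tube around $Z$ is isometric to $[0,\ell]\times D(a)$ for some $\ell,a>0$, with $Z$ as its axis and with its two end faces in $\partial X$.
\item The distance $d$ to $Z$ satisfies $d\leq\delta$ and $d^2|K|\leq\delta$ on $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a smooth embedded arc $Z$ from $x_0$ to $x_1$ which is a normal geodesic near its endpoints, otherwise lies in the interior, and passes through a very fine net. Then property 2 holds for the original metric $g$.

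In Fermi coordinates on a thin tube around $Z$, write $g=g_0+e$ with $g_0=ds^2+dy^2$, and let $\rho=|y|$. The smooth tensor $e$ vanishes on $Z$ and near the end faces, and $e(\partial_\rho,\cdot)=0$ by the Gauss lemma. Let $\psi:[0,\infty)\to[0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For small $a$, replace $g$ in the tube by $g_0+\psi(\rho/a)e$.

This does not change the function $d$. On $\{\rho\leq2a\}$ we have $e=O(a)$, so the new metric has curvature $O(1/a)$ and $d^2|K|=O(a)$ there. It suffices to take $a$ small.
\end{proof}

The next proposition is the inductive step. It says that if a boundary component is large enough compared with its distance to the basepoint, then any cobordism can be attached to it. The new boundary can be made as large as we wish in the same sense. It is essential that $\mu$ does not depend on $W$, $h'$ or $\mu'$.

\begin{prop}\label{step}
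Let $c>c_0$, and let $\Sigma$ be a closed connected $(n-1)$-manifold with a metric $h$ which is flat near some point. There is $\mu=\mu(\Sigma,h,c)\in(0,1]$ with the following property.

Let $W$ be a compact connected manifold with $\partial W=\Sigma\sqcup\Sigma'$, where $\Sigma'$ is nonempty and possibly disconnected. Let $h'$ be a metric on $\Sigma'$ which is flat near some point, and let $\mu'>0$. Then there are $\lambda\geq1$ and a metric on $W$ such that, if $d$ denotes the distance to $\Sigma$:
\begin{enumerate}
\item the metric is a product near $\partial W$, and it induces $h$ on $\Sigma$ and $\lambda^2h'$ on $\Sigma'$;
\item the curvature is $c$-controlled by $d+\mu$;
\item on $\Sigma'$ we have $d\geq1$ and $d+\mu\leq\mu'\lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $c'\in(c_0,c)$, and let $L$ and $w$ be given by Proposition \ref{short} for $c'$. Let $x_0\in\Sigma$ be a point near which $h$ is flat. For a Riemannian manifold $X$, we write $2^kX$ for $X$ with its distances multiplied by $2^k$.

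\emph{Step 1: a chain of blocks.} Give $X=\Sigma\times[0,1]$ a metric which is a product near the boundary and induces $h$ and $4h$ on its two components. Apply Lemma \ref{dense} to the points $(x_0,0)$ and $(x_0,1)$ with $\delta=1/100$. We obtain a tube $[0,\ell]\times D(a)$. Choose $k_0\geq0$ such that
$$w(2^{k+1}\ell)<2^ka\qquad\text{for all }k\geq k_0.$$
All of this depends only on $\Sigma$, $h$ and $c$.

Give $W$ a metric which is a product near the boundary and induces $h$ and $h'$. Apply Lemma \ref{dense} to $x_0$ and a point of $\Sigma'$ near which $h'$ is flat, with $\delta'=\min(1/100,\mu'/2)$. We obtain a tube $[0,\ell']\times D(a')$. Choose $N>k_0$ so large that
$$w\big(2^N(\ell+\ell')\big)<2^Na',\qquad2^N\ell'\geq L,\qquad2^N\mu'\geq6.$$
The blocks glue isometrically to a manifold
$$Y_0=2^{k_0}X\cup2^{k_0+1}X\cup\dots\cup2^{N-1}X\cup2^NW.$$
Their arcs join to an arc $Z$, with arclength $s\in[0,S]$ and $S\geq L$. Their tubes join to a flat tube around $Z$. We have $s\leq2^{k+1}\ell$ in the block $2^kX$ and $s\leq2^N(\ell+\ell')$ in the last block. So the radius of the tube is everywhere greater than $w(s)\geq1$. Attach product collars of length $2$ to all boundary components of $Y_0$, and call the result $Y$. It is diffeomorphic to $W$.

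\emph{Step 2: shortening the arc.} Replace the flat metric of the tube by $g_S$. The new metric on $Y$ is smooth. Let $d_Z$ be the distance to $Z$ in this metric. We claim that the curvature of $Y$ is $c'$-controlled by $d_Z$.

In the tube this follows from $d_Z\leq\rho$. Let $x$ be a point of a block outside the tube, and let $\Delta$ be its old distance to $Z$ within that block. A shortest path to $Z$ crosses the tube radially, so its length has not changed. Hence $d_Z(x)\leq\Delta$, and $d_Z^2|K|\leq1/100$ at $x$.

The collars are flat over the end faces of the tube. At a collar point lying over any other point $x\in\partial Y_0$, the value of $|K|$ is the same as at $x$, and $d_Z\leq\Delta+2\leq3\Delta$. So $d_Z^2|K|\leq9/100$ there. This proves the claim. In the same way, $d_Z\leq2^N\delta'+2$ on the outgoing boundary $\Sigma'$ of $Y$.

\emph{Step 3: moving the incoming boundary past the arc.} Let $V\subset Y$ be the union of the incoming collar and the cylinder $\{0\leq s\leq S+1,\ \rho\leq1\}$, which extends a distance $1$ into the outgoing collar. By Proposition \ref{short}, this cylinder is isometric to $[0,L+1]\times D(1)$. Thus $V$, with its Riemannian metric, depends only on $\Sigma$, $h$ and $c$.

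Push a finger from the incoming collar along the axis of the cylinder. This gives a smooth hypersurface $\Sigma_1$ in the interior of $V$ which, together with the incoming boundary, bounds a copy of $\Sigma\times[0,1]$ containing $Z$. We choose $\Sigma_1$ depending only on $V$. Remove this product region from $Y$. The remaining manifold is diffeomorphic to $W$, with $\Sigma_1$ corresponding to $\Sigma$.

The distance $d$ to $\Sigma_1$ satisfies $d\leq d_Z$, so the curvature is $c'$-controlled by $d$. On $\Sigma'$ we have $d\geq1$ and $d+1\leq2^N\delta'+3\leq2^N\mu'$. We put $\lambda=2^N$.

\emph{Step 4: correcting the boundary metric.} On a normal collar of $\Sigma_1$ contained in $V$, the metric is $d\tau^2+h_\tau$, with $\tau=d$. Replace $h_\tau$ by $(1-\psi)h+\psi h_\tau$, where $\psi(\tau)\in[0,1]$ is equal to $0$ for $\tau\leq\tau_0$ and to $1$ for $\tau\geq\tau_1$. This gives property 1 and does not change $d$. On the collar we have
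$$|K|\leq C_1\big(1+\psi'^2+|\psi''|\big),$$
where $C_1$ depends only on $\Sigma$, $h$ and $c$.

Choose $\tau_1,\eta\in(0,1)$, with $\tau_1$ less than the width of the collar, such that $4C_1(\tau_1^2+2\eta)\leq1/2$. If $\tau_0$ is small enough, we can take for $\psi$ a slowly varying function of $\log\tau$, with $\tau|\psi'|\leq\eta$ and $\tau^2|\psi''|\leq\eta$. Finally choose $\mu\in(0,\tau_0]$ with $(1+\mu/\tau_1)^2c'\leq c$.

Where $d\leq\tau_1$, we have $(d+\mu)^2|K|\leq4C_1(\tau_1^2+2\eta)\leq1/2$. Where $d\geq\tau_1$, the metric is unchanged and $d+\mu\leq(1+\mu/\tau_1)d$. So property 2 holds. Property 3 follows from Step 3, since $\mu\leq1$. The number $\mu$ depends only on $\Sigma$, $h$ and $c$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flex}]
Choose an exhaustion $\Omega_1\subset\Omega_2\subset\cdots$ of $M$ by compact connected smooth domains, each in the interior of the next, such that every component of $M\sm\Omega_i$ has noncompact closure and connected boundary. To arrange this, add the bounded complementary components to the domain. Then join the boundary components of each remaining complementary component by tubes around arcs, which do not disconnect it since $n\geq3$.

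Each component $W$ of $\overline{\Omega_{i+1}\sm\Omega_i}$ is now a cobordism from a single component $\Sigma$ of $\partial\Omega_i$ to a nonempty union $\Sigma'$ of components of $\partial\Omega_{i+1}$. On each component $\Sigma$ of $\partial\Omega_i$ fix a metric $h_\Sigma$ which is flat near a point, and put
$$\mu_\Sigma=\mu(\Sigma,h_\Sigma,c_0+1/i).$$

We construct the metric on $\Omega_i$ by induction. We require it to be a product near $\partial\Omega_i$. We also require that on each boundary component $\Sigma$ it induce $\lambda_\Sigma^2h_\Sigma$ for some $\lambda_\Sigma\geq1$, and that $r\leq\mu_\Sigma\lambda_\Sigma$ on $\Sigma$.

For $i=1$, start with any metric which is a product near the boundary and induces the $h_\Sigma$, and fix a basepoint. Attach collars $\Sigma\times[0,1]$ with metrics $d\tau^2+q(\tau)^2h_\Sigma$, where $q=1$ near $0$ and $q=\lambda_\Sigma$ near $1$. The resulting bound on $r$ does not depend on $\lambda_\Sigma$, so it suffices to take $\lambda_\Sigma$ large.

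Suppose that the metric is given on $\Omega_i$, and let $W$ be as above. Apply Proposition \ref{step} to $W$, taking for $h'$ the chosen metrics on the components of $\Sigma'$ and for $\mu'$ the least of their constants. Multiply the distances in $W$ by $\lambda_\Sigma$ and glue $W$ to $\Omega_i$. On $W$ we then have $r\leq\lambda_\Sigma(d+\mu_\Sigma)$, where $d$ is the function of Proposition \ref{step}. Hence the inductive requirement holds on $\Sigma'$, with the factor $\lambda_\Sigma\lambda$, and the curvature of $W$ is $(c_0+1/i)$-controlled by $r$. Later steps can only decrease $r$, so they preserve this bound.

We obtain a smooth metric on $M$. It is complete, because the distance from $\partial\Omega_i$ to $\partial\Omega_{i+1}$ is at least $1$. Outside $\Omega_i$, its curvature is $(c_0+1/i)$-controlled by $r$. Thus $A^-\leq3/4$ in case 1), $A\leq3/4$ in case 2), and $A\leq1$ in case 3).
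\end{proof}

\end{document}
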